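\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\kbar}{\overline{k}}
\newcommand{\ks}{{}^{*}k}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\ov}{\overline}
\newcommand{\step}[1]{\medskip\noindent{\tt Step #1.}\ }

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\begin{center}
{\bf\Large Galois orbits of the zeros of power sums on a curve:\\[1mm]
equidistribution, limit of the heights,\\[1mm]
and a question of Levin}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

{\sc Abstract.}
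Let $f_1,\dots,f_s$ be rational functions on a curve over a number field, multiplicatively independent modulo constants, and let $F$ be an irreducible polynomial over the function field. By a theorem of Amoroso, Masser and Zannier, the zeros of the functions $F(f_1^n,\dots,f_s^n)$ that do not vanish identically have bounded height. We prove that the Galois orbits of any sequence of distinct zeros are equidistributed at every place, and that their heights converge to an explicit limit. For instance, the heights of the solutions of
$$
t^n+(1-t)^n=1\qquad(n\ge2)
$$
tend to $0.3230\dots$. The zeros are in general not points of small height. As an application, we answer Levin's question on the points of a curve in a torus that have a power on another curve.

\section{Introduction and the main results}\label{S:intro}

Let $k$ be a number field and $B$ a smooth, projective, geometrically irreducible curve over $k$. Let $f_1,\dots,f_s\in k(B)^\times$ be multiplicatively independent modulo constants, meaning that no nontrivial monomial in them is constant. For $\bn\in\Z^s$ write $f^{\bn}=(f_1^{n_1},\dots,f_s^{n_s})$. Let
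$$
F=\sum_{m\in\mathcal S}a_mX_1^{m_1}\cdots X_s^{m_s},\qquad a_m\in k(B)^\times,\quad \#\mathcal S\ge2,
$$
be irreducible in $k(B)[X_1,\dots,X_s]$. We study the equation
\begin{equation}\label{E:main}
F(f^{\bn})(t)=0
\end{equation}
in the unknowns $t\in B(\kbar)$ and $\bn\in\Z^s$. We always discard the $\bn$ for which $F(f^{\bn})$ vanishes identically, as well as the zeros and poles of the $f_i$ and the $a_m$.

Beukers \cite{Be} proved that the solutions of $t^n+(1-t)^n=1$, $n\ge2$, have bounded height. Amoroso, Masser and Zannier \cite{AMZ} proved the same for (\ref{E:main}) and for more general equations. On the analytic side, the complex zeros of a linear recurrence of polynomials accumulate on a real curve described by Beraha, Kahane and Weiss \cite{BKW}. That description concerns the set of all zeros. It says nothing about a single irreducible factor, and no general irreducibility theorem is available for these sequences. We determine here the asymptotic height of an individual solution and the distribution of its conjugates.

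Let $\ov L_{\bn}$ be the pull-back of $\mathcal O(1)$, with its canonical adelic metric, under the morphism from $B$ to projective space with coordinates $f_1^{m_1n_1}\cdots f_s^{m_sn_s}$, $m\in\mathcal S$.

\begin{theorem}\label{T:main}
Let $(t_j,\bn_j)_{j\ge1}$ be solutions of $(\ref{E:main})$ such that the $t_j$ are pairwise distinct and $\min_i|n_{j,i}|\to\infty$. Then, for every adelic line bundle $\ov H$ on $B$,
$$
\lim_{j\to\infty}\left(h_{\ov H}(t_j)-\frac{\ov H\cdot\ov L_{\bn_j}}{\deg L_{\bn_j}}\right)=0 .
$$
\end{theorem}

Suppose that all the exponents are equal to one integer $n\ge1$. Then $\ov L_{\bn}=n\ov L$ with $\ov L=\ov L_{(1,\dots,1)}$, and each $n$ contributes only finitely many solutions. Taking for $\ov H$, among others, the trivial bundle with its metric changed at one place, we obtain the following statement.

\begin{corollary}\label{C:equi}
Let $t_1,t_2,\dots$ be pairwise distinct, each a solution of $(\ref{E:main})$ for some $\bn=(n,\dots,n)$ with $n\ge1$. Then $h_{\ov H}(t_j)\to\ov H\cdot\ov L/\deg L$ for every adelic line bundle $\ov H$. At every place $w$ of $k$, the uniform probability measure on the Galois orbit of $t_j$ converges weakly, on the analytic curve $B_w^{\rm an}$, to
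$$
\mu_w=c_1(\ov L)_w/\deg L.
$$
\end{corollary}

At an infinite place, $\mu_w$ is proportional to $dd^c\max_{m\in\mathcal S}\log|f_1^{m_1}\cdots f_s^{m_s}|$ away from the zeros and poles of the $f_i$. It is carried by the curve of \cite{BKW}. The equidistribution theorems for small points \cite{SUZ,Bi,Yu} require $h_{\ov L}(t_j)\to\ov L^2/(2\deg L)$. Here the limit is twice that number, so they apply to $\ov L$ only when $\ov L^2=0$.

The proof of Theorem \ref{T:main} rests on the next result, in which the heights of the two polynomials are unrestricted.

\begin{theorem}\label{T:generic}
Let $z\in k(B)$ be nonconstant and let $e\ge1$. Let $t_j\in B(\kbar)$ be pairwise distinct points of bounded height, and let $\bn_j\in\Z^s$ satisfy $\min_i|n_{j,i}|\to\infty$. For all large $j$, any two nonzero polynomials in $k[X_0,\dots,X_s]$ of degree at most $e$ that vanish at $\bigl(z(t_j),f^{\bn_j}(t_j)\bigr)$ have a nonconstant common factor.
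\end{theorem}

Theorem \ref{T:generic} also answers a question of Levin \cite[p.~39]{Za}. We write $[n]$ for the $n$-th power map of a torus.

\begin{theorem}\label{T:Levin}
Let $C_1,C_2\subset\Gm^N$ be irreducible closed curves over $\Qbar$. Assume that $C_1$ lies in no algebraic subgroup of dimension $1$, and that $C_1\cup C_2$ lies in no algebraic subgroup of dimension $2$. Then only finitely many $t\in C_1$ satisfy $t^n\in C_2$ for some $n\ge1$ with $[n]C_1\not\subset C_2$.
\end{theorem}

Zannier \cite{Za} showed that a statement of this kind follows from Zilber's conjecture. Bays and Habegger \cite{BH} proved it when $C_1=C_2$ lies in no proper algebraic subgroup and some conjugate of this curve meets the maximal compact subgroup in a finite set. Boxall \cite{Bo} stated it as a conjecture for complex curves and proved it when one of the curves is not defined over $\Qbar$, so Theorem \ref{T:Levin} supplies the remaining case. The abelian analogue was recently proved by Barroero, Dill and K\"uhne \cite{BDK}, through a strengthening of the Vojta--R\'emond inequality; see also Smith \cite{Sm}.

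Our auxiliary function lives on the product of $B$ with a hypersurface, as in the method of Vojta \cite{Vo} and Faltings \cite{Fa}. R\'emond's toric version \cite{Re} of that method was applied to the pair $(t,t^n)$ in \cite{BH}. The zero estimate usually requires $t$ to have large height; here it comes from the large degree of $t$. The function is provided by Yuan's theorem \cite{Yu} and is used in the variational manner of \cite{SUZ}. To prove Theorem \ref{T:generic} we compare two expressions for one limit measure. This device goes back to the proofs of the Bogomolov conjecture by Ullmo and Zhang, and DeMarco and Mavraki \cite{DM} have used it for unlikely intersections. We obtain no rate of convergence, and we do not treat the arbitrary finitely generated groups allowed in \cite{AMZ}.

It remains to fix conventions. For a place $w$ of a number field $K$, the absolute value $|\cdot|_w$ extends a standard one on $\Q$, and $d_w=[K_w:\Q_w]/[K:\Q]$. The height $h(P)$ of a polynomial is the projective height of its coefficients. Adelic line bundles \cite{Zh} have continuous metrics and are written additively. Arithmetic intersection numbers are divided by $[k:\Q]$.

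Given $g_0,\dots,g_l\in k(B)^\times$, let $\ov L(g_0,\dots,g_l)$ be the pull-back of the canonically metrized $\mathcal O(1)$ by $(g_0:\dots:g_l)$. It is nef, and it has a rational section whose Green function (minus the logarithm of the norm) is $\psi_w=\max_i\log|g_i|_w$. We call a bundle \emph{elementary} if it is obtained from such a bundle by adding continuous functions to $\psi_w$ at the infinite places. For an elementary $\ov H$ and for $t$ outside the zeros and poles of the $g_i$,
$$
h_{\ov H}(t)=\sum_w d_w\psi_w(t),
$$
summed over the places of $k(t)$. For $c\ge0$, let $\ov c$ be the trivial bundle with $\psi_w=c$ at the infinite places and $\psi_w=0$ elsewhere. It is nef, and $\ov c\cdot\ov H=c\deg H$. We shall use two standard facts.

\smallskip
(A) If the Green functions of $\ov L'$ and $\ov L''$ satisfy $\psi'_w\le\psi''_w$ at all places, then $\ov H\cdot\ov L'\le\ov H\cdot\ov L''$ for every nef $\ov H$. Indeed, $\ov L''-\ov L'$ is effective.

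\smallskip
(B) Every adelic line bundle on $B$ is a uniform limit of $\Q$-linear combinations of nef elementary bundles. Indeed, model metrics are dense \cite[\S3]{Yu}, and a smooth hermitian line bundle on a projective model is a difference of two arithmetically ample ones that are generated by global sections.

\section{Examples}\label{S:examples}

Take $k=\Q$ and $B=\PP^1$. Let $f_1,\dots,f_s\in\Z[T]$ be multiplicatively independent modulo constants, and let $a_0,\dots,a_s\in\Q(T)^\times$.

\begin{corollary}\label{C:limit}
Along any sequence of distinct solutions $t$ of the equations $a_0+a_1f_1^n+\dots+a_sf_s^n=0$, $n\ge1$, the Weil height $h(t)$ tends to
$$
\frac1{\max_i\deg f_i}\int_0^1\log\max\bigl\{1,|f_1(e^{2\pi i\theta})|,\dots,|f_s(e^{2\pi i\theta})|\bigr\}\,d\theta .
$$
\end{corollary}

\begin{proof}
Apply Corollary \ref{C:equi} with $\ov H=\ov L(1,T)$, and compute $\ov H\cdot\ov L$ with the section $1$ of $L$. Its divisor is supported at $\infty$, which has height $0$. At each prime its Green function vanishes at the Gauss point. Only the archimedean integral remains.
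\end{proof}

For $t^n+(1-t)^n=1$ the limit is the logarithmic Mahler measure of $1+x+y$. By Smyth \cite{Smy}, it equals
$$
\frac{3\sqrt3}{4\pi}L(2,\chi_{-3})=0.3230\dots
$$
So the Mahler measures of the irreducible factors $P$ of the polynomials $T^n+(1-T)^n-1$, $n\ge2$, satisfy $M(P)^{1/\deg P}\to1.3813\dots$. For
$$
t^n+(1-t)^n+(1+t)^n=1,
$$
Denz obtained the bound $h(t)\le856\log2$ (see \cite[\S1]{AMZ}). The limit is $2G/\pi=0.5831\dots$, where $G$ is Catalan's constant.

Let $w$ be a finite place and $K_w$ a finite extension of $k_w$. The measure $\mu_w$ is carried by finitely many non-classical points, while $B(K_w)$ is compact in $B_w^{\rm an}$. Hence only finitely many solutions with equal positive exponents have all their conjugates in $B(K_w)$. In particular, only finitely many are totally $p$-adic.

Irreducibility of $F$ cannot be dropped, as $F=(X_1-1)(X_2-1)$ shows. Consider, however, any power sum $\sum a_i\lambda_i^n$ such that the group generated by the ratios $\lambda_i/\lambda_{i'}$ contains no constants other than roots of unity. After splitting $n$ into residue classes and factoring, we are reduced to finitely many equations (\ref{E:main}). There are then finitely many possible limit measures.

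Ostafe and Shparlinski \cite[\S2.1]{OS} asked for conditions under which two recurrences of rational functions have finitely many common zeros, and they treated binary recurrences. The following criterion holds in all orders.

\begin{corollary}
Let $f_1,\dots,f_r,g_1,\dots,g_{r'}\in k(T)^\times$ be multiplicatively independent modulo constants, with $r,r'\ge1$. Put $u_n=a_0+\sum a_if_i^n$ and $v_m=b_0+\sum b_ig_i^m$, with $a_i,b_i\in k(T)^\times$. Only finitely many $t\in\kbar$ are common zeros of a nonzero $u_n$ and a nonzero $v_m$ with $n,m\ge1$.
\end{corollary}

\begin{proof}
Along a sequence of distinct common zeros, both $n$ and $m$ tend to infinity, and the height is bounded by Lemma \ref{L:AMZ} below. After clearing denominators and removing contents, the two linear forms become distinct irreducible polynomials in $T$ and $r+r'$ further variables. This contradicts Theorem \ref{T:generic} with $z=T$.
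\end{proof}

\section{Auxiliary results}

\subsection{Bounded height}

The next lemma consists of a special case of \cite[Theorem 1.2]{AMZ} and of the corollary that follows that theorem.

\begin{lemma}\label{L:AMZ}
{\rm(a)} The points $t$ that occur in solutions of $(\ref{E:main})$ have bounded height.

{\rm(b)} Let $C\subset\Gm^N$ be a curve and $V\subset\Gm^N$ a subvariety, both over $\Qbar$. The points $t\in C(\Qbar)$ such that $t^n\in V$ for some $n$ with $[n]C\not\subset V$ have bounded height.
\end{lemma}

\subsection{Small sections}

We use Yuan's bigness theorem \cite[Theorem 2.2]{Yu} in its form for nef adelic line bundles \cite[Theorem 5.2.2]{YZ}.

\begin{lemma}\label{L:Yuan}
Let $W$ be an integral projective variety of dimension $N$ over $k$. Let $\ov L_1,\ov L_2$ be nef adelic line bundles on $W$ with
$$
\ov L_1^{N+1}>(N+1)\,\ov L_1^N\cdot\ov L_2 .
$$
Then, for some $D\ge1$, the bundle $D(\ov L_1-\ov L_2)$ has a nonzero global section of supremum norm at most $1$ at every place.
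\end{lemma}

\subsection{A zero estimate}

\begin{lemma}\label{L:product}
Given $r\ge1$ and $0<\sigma\le1$, there is $C=C(r,\sigma)$ with the following property. Let $Q\in k[x,y_1,\dots,y_r]$ be nonzero, of degree at most $d_1$ in $x$ and at most $d_2$ in $y$, where $d_1\ge Cd_2\ge C$. Suppose that all the derivatives $\partial_x^a\partial_y^bQ$ with $a/d_1+|b|/d_2\le\sigma$ vanish at $(\alpha,\beta)\in\kbar\times\kbar^{\,r}$. Then either $[k(\alpha):k]\le C$, or $\beta$ is a zero of a nonzero polynomial in $k[y]$ of degree at most $C$.
\end{lemma}

\begin{proof}
Bihomogenize $Q$. Let $Z_\rho\subset\PP^1\times\PP^r$ be the common zero set of its derivatives of weighted order at most $\rho$, and put $\sigma'=\sigma/(r+1)$. Since $\dim Z_0\le r$, two consecutive sets in the chain $Z_0\supset Z_{\sigma'}\supset\dots\supset Z_{(r+1)\sigma'}$ share an irreducible component through $(\alpha,\beta)$.

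We now apply Faltings's product theorem \cite{Fa}, in Evertse's version \cite[Theorem 1]{Ev}. It states that, once $d_1/d_2$ exceeds a bound depending on $r$ and $\sigma'$, such a component is a product $Z'\times Z''$. It also states that the degrees of $Z'$ and $Z''$, and the degree over $k$ of a field of definition for them, are bounded in terms of $r$ and $\sigma'$.

If $Z'$ is a point, we get the first alternative. Otherwise $Z''\ne\PP^r$, and the union of its conjugates lies in a hypersurface of bounded degree defined over $k$.
\end{proof}

\subsection{Local parametrizations}

\begin{lemma}\label{L:implicit}
Let $K$ be a number field and $0<\delta<1$. Let $P\in K[\xi_1,\dots,\xi_r,\eta]$ have degree at most $e$, with $P(0)=0$ and $\partial_\eta P(0)\ne0$. Let $\eta(\xi)\in K[[\xi]]$ be the solution of $P=0$ without constant term. There are radii $\rho_w\in(0,1]$, almost all equal to $1$, with
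$$
\sum_wd_w\log(1/\rho_w)\le2h(P)+C(e,r,\delta),
$$
such that $\eta(\xi)$ converges on the polydisc $\max_i|\xi_i|_w<\rho_w$. On this polydisc, $|\xi_i|_w$ and $|\eta(\xi)|_w$ are less than $1$ if $w$ is finite, and at most $\delta$ if $w$ is infinite.
\end{lemma}

\begin{proof}
Normalize $\partial_\eta P(0)=1$. Let $A$ be a coefficient of $P$ of largest $w$-adic absolute value, and put $A_w=|A|_w\ge1$. Then $\sum d_w\log A_w=h(P)$. Substitute $\xi=A^{-2}\xi'$ and $\eta=A^{-1}\eta'$. The equation becomes $\eta'=R(\xi',\eta')$, where $R$ has no constant term, has no term $c\eta'$, and has all its coefficients of absolute value at most $1$.

If $w$ is finite, the series $\eta'$ has integral coefficients, and we take $\rho_w=A_w^{-2}$. If $w$ is infinite, $\eta'$ is majorized by the solution of the equation in which all the permitted coefficients equal $1$. That solution converges near $0$, so we may take $\rho_w=cA_w^{-2}$ with a small $c=c(e,r,\delta)$.
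\end{proof}

\subsection{Piecewise harmonic functions}

Embed $k$ in $\C$. Let $B'$ be the complement in $B(\C)$ of a finite set that contains the zeros and poles of the $f_i$. Put $\log|f|=(\log|f_1|,\dots,\log|f_s|)$. To a finite set $\Lambda\subset\R^s$ and real numbers $\alpha_\lambda$ we attach the function
\begin{equation}\label{E:U}
U=\max_{\lambda\in\Lambda}\bigl(\alpha_\lambda+\lambda\cdot\log|f|\bigr)\quad\text{on }B'.
\end{equation}

\begin{lemma}\label{L:harmonic}
If $\#\Lambda\ge2$, there is a nonzero $\omega\in\R^s$ with the following property. Whenever $U'$ is of the form $(\ref{E:U})$ for a set $\Lambda'$ and $U-U'$ is harmonic, $\omega$ is a difference of two elements of $\Lambda'$.
\end{lemma}

\begin{proof}
The divisors of the $f_i$ are linearly independent and have degree $0$. So for $\lambda\ne0$ the harmonic function $\lambda\cdot\log|f|$ is unbounded above, and it is constant on no open set. Hence $U$ coincides, locally on a dense open set, with one of the functions in (\ref{E:U}). If only one $\lambda$ occurred in this way, then $(\tilde\lambda-\lambda)\cdot\log|f|$ would be bounded above for every $\tilde\lambda\in\Lambda$. So two distinct vectors $\lambda_1,\lambda_2$ occur, on open sets $O_1,O_2$. Put $\omega=\lambda_1-\lambda_2$.

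Shrink $O_i$ so that $U'$ is given on it by a single $\lambda_i'\in\Lambda'$. The function $U-U'-(\lambda_i-\lambda_i')\cdot\log|f|$ is harmonic on $B'$ and constant on $O_i$, hence constant. Therefore $\lambda_1-\lambda'_1=\lambda_2-\lambda'_2$.
\end{proof}

\subsection{Relations of bounded degree}\label{SS:ultra}

Let $z$, $t_j$ and $\bn_j$ be as in Theorem \ref{T:generic}. Fix a non-principal ultrafilter on the set of indices $j$. From now on, limits and the words ``almost all $j$'' refer to it. Let $\ks$ be the ultrapower of $k$, viewed inside the ultrapower $\Omega$ of $\kbar$. A polynomial over $\ks$ is the class of a sequence of polynomials over $k$ of bounded degree. By \L o\'s's theorem, irreducibility, coprimality and vanishing at a point hold over $\ks$ exactly when they hold for almost all $j$. Define elements of $\Omega$ by
$$
x_0=\bigl(z(t_j)\bigr)_j,\qquad x_i=\bigl(f_i(t_j)^{n_{j,i}}\bigr)_j\quad(1\le i\le s).
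$$
By Northcott's theorem, $[k(z(t_j)):k]\to\infty$. Thus $x_0$ is transcendental over $\ks$.

A \emph{circuit} is a minimal set $I\subset\{1,\dots,s\}$ such that the $x_i$, $i\in I$, are algebraically dependent over $\ks(x_0)$. For a circuit $I$, the relations over $\ks$ between $x_0$ and the $x_i$, $i\in I$, are the multiples of one irreducible polynomial $(G_j)_j$. We write
$$
G_j=\sum_{m\in\mathcal T}c_{j,m}X^m,\qquad c_{j,m}\in k^\times,
$$
where the support $\mathcal T$ does not depend on $j$ and one coefficient equals $1$. This polynomial is divisible by no variable, and each $X_i$, $i\in I$, occurs in it. Put
$$
\gamma_j=\bigl(z,(f_i^{n_{j,i}})_{i\in I}\bigr),\qquad
\ov L_j=\ov L\bigl((c_{j,m}\gamma_j^m)_{m\in\mathcal T}\bigr).
$$

\begin{proposition}\label{P:key}
For every circuit $I$ and every adelic line bundle $\ov H$ on $B$,
$$
\lim_j\left(h_{\ov H}(t_j)-\frac{\ov H\cdot\ov L_j}{\deg L_j}\right)=0 .
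$$
\end{proposition}

\section{Proof of Proposition \ref{P:key}}\label{S:key}

We may assume that $I=\{1,\dots,r\}$. We drop the index $j$; all assertions are made for almost all $j$. Put
$$
N=r+1,\qquad e=\deg G,\qquad n=\max_{i\in I}|n_i|,\qquad v=(v_0,\dots,v_r)=\gamma(t).
$$
Fix nef elementary bundles $\ov H_1,\ov H_2$, and put $\ell_i=\ov H_i\cdot\ov L/\deg L$. We shall prove that, for every $\tau\in(0,1)$,
\begin{equation}\label{E:goal}
\bigl(h_{\ov H_1}(t)-\ell_1\bigr)-\bigl(h_{\ov H_2}(t)-\ell_2\bigr)\ge-6\tau .
\end{equation}
Taking $\ov H_1$ or $\ov H_2$ trivial then gives the proposition for nef elementary $\ov H$, and the general case follows from (B).

Small parameters $\varepsilon,\delta,\sigma>0$ will be chosen in this order, after $\tau$ and independently of $j$. The positive constants $\kappa_1,\kappa_2,\dots$ depend neither on $j$ nor on these four parameters.

\step1 We claim that
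\begin{equation}\label{E:sizes}
h(G)\le\kappa_1n,\qquad n/\kappa_2\le\deg L\le\kappa_2n,\qquad0\le\ell_i\le\kappa_3 .
\end{equation}

Up to a scalar, $G$ is the only polynomial over $k$ with support in $\mathcal T$ that vanishes at $v$. By Galois descent, it is also the only one over $\kbar$ that vanishes at all the conjugates of $v$. Choose $\#\mathcal T-1$ conjugates that give independent linear conditions. Since $t$ has bounded height, $h(v_i)=O(n)$, and Cramer's rule gives the first bound.

The upper bound for $\deg L$ is clear. For the lower bound, choose $i$ with $|n_i|=n$, and $m,m'\in\mathcal T$ with $m_i\ne m_i'$. Then $\deg L$ is at least the degree of the function $\gamma^{m-m'}$. That degree is $\gg n$, because the divisors of $f_1,\dots,f_s$ are linearly independent and $n\to\infty$.

Finally, the Green function of $\ov L$ is at most
$$
\max_m\log|c_m|_w+e\log^+|z|_w+en\sum_{i\in I}\bigl|\log|f_i|_w\bigr| .
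$$
So $\ov H_i\cdot\ov L=O(n)$ by (A). This intersection number is nonnegative because both bundles are nef.

\step2 Let $Y_0,\dots,Y_r$ be affine coordinates on $\PP^N$. The expression
$$
\Phi=\sum_{m\in\mathcal T}c_m\gamma^mY^m
$$
defines a global section of $L\boxtimes\mathcal O(e)$ on $B\times\PP^N$. Let $W$ be its divisor, and let $Z\subset\Gm^N$ be the hypersurface $G=0$.

The coefficients of $\Phi$ generate $L$, so $W$ contains no fibre over $B$. Since $G$ has degree $e$ and is divisible by no variable, $W$ contains no product of $B$ with a coordinate hyperplane. Away from the zeros and poles of $\gamma$, the substitution
\begin{equation}\label{E:subst}
Y_i=X_i/\gamma_i(T),\qquad T\in B,\quad X\in Z,
\end{equation}
identifies $B\times Z$ with $W\cap(B\times\Gm^N)$. Hence $W$ is integral, of dimension $N$.

Let $\ov M$ be the pull-back of the canonically metrized $\mathcal O(1)$ on $\PP^N$. For nef elementary bundles $\ov A,\ov A'$ on $B$, pulled back to $W$, we have
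\begin{equation}\label{E:inter}
\bigl|\ov M^N\cdot\ov A-\ov L\cdot\ov A\bigr|\le\kappa_4\deg A,\qquad
\ov M^{N-1}\cdot\ov A\cdot\ov A'=e\,(\ov A\cdot\ov A').
\end{equation}
Here the products that involve $\ov M$ are taken on $W$, and the others on $B$. Moreover, any product with three factors coming from $B$ vanishes.

The last two assertions follow from the projection formula. For the first, the induction formula \cite{CLT} on $B\times\PP^N$ gives
$$
(\ov M^N\cdot\ov A)_W=\ov M^N\cdot\ov A\cdot(\ov L+e\ov M)+\sum_wd_w\int\log\|\Phi\|_w\;c_1(\ov A)_w\,c_1(\ov M)_w^N .
$$
The first term on the right equals $\ov L\cdot\ov A$, because $\PP^N$ has canonical height $0$. At a finite place the integrand vanishes on the support of the measure, by the definition of the Gauss norm. At an infinite place we first integrate over the unit torus of $\PP^N$. This gives the logarithm of the ratio between the Mahler measure of $\Phi(T,\cdot)$ and its largest coefficient, which is bounded in terms of $e$ and $N$. This proves (\ref{E:inter}).

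\step3 We construct the auxiliary function. Put $q=\lfloor\varepsilon n\rfloor$ and
$$
\ov A_1=q\bigl(\ov H_1+\ov{\ell_2+\tau}\bigr),\qquad\ov A_2=q\bigl(\ov H_2+\ov{\ell_1}\bigr).
$$
These bundles are nef, and $\ov L\cdot(\ov A_1-\ov A_2)=q\tau\deg L$. All products of nef bundles are nonnegative. So (\ref{E:sizes}) and (\ref{E:inter}) give
\begin{align*}
\frac{(\ov M+\ov A_1)^{N+1}}{N+1}-(\ov M+\ov A_1)^N\cdot\ov A_2
&\ge\ov M^N\cdot(\ov A_1-\ov A_2)-Ne\,(\ov A_1\cdot\ov A_2)\\
&\ge q\,(\tau n/\kappa_2-\kappa_5-\kappa_5q).
\end{align*}
Fix $\varepsilon\in(0,1)$ with $\varepsilon\le\tau/(2\kappa_2\kappa_5)$. The right side is then positive, since $n\to\infty$. By Lemma \ref{L:Yuan}, there are $D\ge1$ and a nonzero section of $D(\ov M+\ov A_1-\ov A_2)$ of norm at most $1$ at every place.

Choose, independently of $j$, a finite set $\mathcal G\subset k(B)^\times$. It is to contain $z$, the $f_i$, the functions defining $\ov H_1$ and $\ov H_2$, and the coordinates of a projective embedding of $B$, one of which is $1$. Let $p$ be a nonzero polynomial over $k$ that vanishes at the finite critical values of $z$, and at the finite values of $z$ on the zeros and poles of all these functions. Add $p(z)$ to $\mathcal G$, and put
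$$
B^0=\{z\ne\infty,\ p(z)\ne0\}.
$$
Then $\mathcal G$ embeds $B^0$ as a closed subvariety of a torus, and $z$ makes $B^0$ finite and \'etale over $\{p\ne0\}$. We have $t\in B^0$.

Write $q\psi_w$ for the Green function of $\ov A_1-\ov A_2$. Thus
\begin{equation}\label{E:psi}
\sum_wd_w\psi_w(t)=\bigl(h_{\ov H_1}(t)-\ell_1\bigr)-\bigl(h_{\ov H_2}(t)-\ell_2\bigr)+\tau .
\end{equation}
Through (\ref{E:subst}), our section becomes a nonzero regular function $S$ on $B^0\times Z$, defined over $k$. At every place $w$ and every $\C_w$-point it satisfies
\begin{equation}\label{E:S}
\log|S(T,X)|_w\le D\max_{0\le i\le r}\log^+\left|\frac{X_i}{\gamma_i(T)}\right|_w+Dq\,\psi_w(T).
\end{equation}

\step4 We bound the order of vanishing of $S$ at $(t,v)$. Write $X'=(X_0,\dots,X_{r-1})$ and $v'=(v_0,\dots,v_{r-1})$. By the minimality of $I$, the elements $x_0,\dots,x_{r-1}$ are algebraically independent over $\ks$. So, for each fixed $C$, the point $v'$ is a zero of no nonzero polynomial over $k$ of degree at most $C$.

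View $G$ as a polynomial in $X_r$, with leading coefficient $G^+(X')$. Let $\Delta(X')$ be the product of $X_0\cdots X_{r-1}$, of $G^+$, of the constant coefficient, and of the discriminant. It is nonzero and of bounded degree, so $\Delta(v')\ne0$. Let $Z^0\subset Z$ be the open set $\Delta\ne0$. The map
$$
(z,X'):B^0\times Z^0\longrightarrow\{p\ne0\}\times\{\Delta\ne0\}
$$
is finite and \'etale, of degree at most $e\deg z$. Hence
$$
\xi=z/z(t)-1,\qquad\xi_i=X_i/v_i-1\quad(0\le i<r)
$$
are local coordinates at $(t,v)$. Expand $S=\sum S_{a,b}\,\xi^a\xi_0^{b_0}\cdots\xi_{r-1}^{b_{r-1}}$, with $S_{a,b}\in k(t)$. We claim that, for each fixed $\sigma$, there is a pair $(a,b)$ with
\begin{equation}\label{E:index}
S_{a,b}\ne0,\qquad a\le\sigma\kappa_7nD,\qquad|b|\le\sigma\kappa_7D .
\end{equation}

Let $R$ be the norm of $S$ for the above map. It is nonzero, because $B^0\times Z^0$ is integral. Fix an infinite place. Up to constant factors, the $|g(T)|^{\pm1}$, $g\in\mathcal G$, are bounded by a fixed power of $(1+|z|)^{1+\deg p}/|p(z)|$. Similarly, $1$ and the $|X_i|$ are bounded on $Z^0$ by a multiple of $(1+|X'|)^e/|G^+(X')|$. Since $q\le n$, the bound (\ref{E:S}) gives
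$$
|R(z,X')|\le c\left(\frac{(1+|z|)^{1+\deg p}}{|p(z)|}\right)^{\kappa_6nD}\left(\frac{(1+|X'|)^e}{|G^+(X')|}\right)^{\kappa_6D},
$$
where $\kappa_6$ is an integer and $c$ may depend on $j$ and $D$. Therefore
$$
Q=p(z)^{\kappa_6nD}\,G^+(X')^{\kappa_6D}R
$$
is a nonzero polynomial over $k$. For a suitable integer $\kappa_7$, it has degree at most $d_1=\kappa_7nD$ in $z$ and at most $d_2=\kappa_7D$ in $X'$.

On $B^0\times Z^0$, the function $Q$ is the product of $S$ and a regular function. If (\ref{E:index}) failed, then $Q$ would satisfy the vanishing hypothesis of Lemma \ref{L:product} at $(z(t),v')$. But $d_1/d_2=n\to\infty$ and $[k(z(t)):k]\to\infty$, and $v'$ satisfies no equation of bounded degree. This contradiction proves the claim.

\step5 We construct polydiscs around $(t,v)$. For $g\in\mathcal G$, let $P_g$ be the irreducible polynomial over $k$ with $P_g(z,g)=0$. Its derivative in the second variable vanishes at only finitely many points of $B^0$, hence not at $t$. Apply Lemma \ref{L:implicit}, over $K=k(t)$, to the polynomials
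$$
P_g\bigl(z(t)(1+\xi),\,g(t)(1+\eta)\bigr),
$$
whose heights are bounded. Apply it also to
$$
G\bigl(v_0(1+\xi_0),\dots,v_{r-1}(1+\xi_{r-1}),v_r(1+\eta)\bigr),
$$
whose height is $O(n)$ by (\ref{E:sizes}); here the derivative condition holds because $\Delta(v')\ne0$. We obtain radii $\rho_w,\rho_w'\le1$ with
\begin{equation}\label{E:radii}
\sum_wd_w\log(1/\rho_w)\le C_\delta,\qquad\sum_wd_w\log(1/\rho'_w)\le C_\delta n,
\end{equation}
where $C_\delta$ is independent of $j$.

On the polydisc $|\xi|_w<\rho_w$, $|\xi_i|_w<\rho_w'$, the Taylor series of the functions $g^{\pm1}$ and $X_i^{\pm1}$ converge. They define a point $(T,X)$ of $B^0\times Z$, and the series of $S$ converges to $S(T,X)$. All the ratios $g(T)/g(t)$ and $X_i/v_i$ have absolute value $1$ if $w$ is finite, and lie within $\delta$ of $1$ if $w$ is infinite.

Recall that $v_i=\gamma_i(t)$. For finite $w$ we get $|X_i/\gamma_i(T)|_w=1$ and $\psi_w(T)=\psi_w(t)$. For infinite $w$ we get $|X_i/\gamma_i(T)|_w\le(1-\delta)^{-2n}$. In that case $T$ is also at distance $O(\delta)$ from $t$ in the chosen projective embedding. Fix $\delta$ so small that $-2\log(1-\delta)\le\varepsilon\tau$ and that $\psi_w(T)\le\psi_w(t)+\tau$ at the infinite places. The second condition can be met independently of $j$, by uniform continuity. Now (\ref{E:S}) shows that, on the polydisc,
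\begin{equation}\label{E:sup}
\frac1D\log|S|_w\le q\psi_w(t)+
\begin{cases}0&\text{if $w$ is finite},\\ \varepsilon\tau n+q\tau&\text{if $w$ is infinite}.\end{cases}
\end{equation}

\step6 Fix $\sigma\le1$ with $2\sigma\kappa_7C_\delta\le\varepsilon\tau$, and take $(a,b)$ as in (\ref{E:index}). By Cauchy's inequality,
$$
\log|S_{a,b}|_w\le\sup\log|S|_w+a\log(1/\rho_w)+|b|\log(1/\rho'_w),
$$
the supremum being taken over the polydisc. Multiply by $d_w$ and sum over $w$. The product formula, with (\ref{E:index}), (\ref{E:radii}) and (\ref{E:sup}), yields
$$
0\le q\sum_wd_w\psi_w(t)+q\tau+2\varepsilon\tau n .
$$
Since $\varepsilon n\le2q$, we get $\sum_wd_w\psi_w(t)\ge-5\tau$. In view of (\ref{E:psi}), this is (\ref{E:goal}).\qed

\section{Proofs of the theorems}

\subsection{Proof of Theorem \ref{T:generic}}

With the notation of \S\ref{SS:ultra}, we show that
\begin{equation}\label{E:trdeg}
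\operatorname{trdeg}\bigl(\ks(x_0,\dots,x_s)/\ks\bigr)\ge s .
\end{equation}
This implies the theorem. Indeed, if the theorem failed for infinitely many $j$, we could choose the ultrafilter to contain the set of these $j$. Then $(x_0,\dots,x_s)$ would be a common zero of two coprime polynomials over $\ks$, contrary to (\ref{E:trdeg}).

Fix an infinite place $w$ of $k$, and let $B'$ be $B(\C)$ with the zeros and poles of $z,f_1,\dots,f_s$ removed. Let $I$ be a circuit. By (\ref{E:sizes}), the limits
$$
\alpha_m=\lim_j\frac{\log|c_{j,m}|_w}{\deg L_j}\quad(m\in\mathcal T),\qquad
\nu_i=\lim_j\frac{n_{j,i}}{\deg L_j}\quad(i\in I)
$$
are finite, and some $\nu_i$ is nonzero. The Green function of $\ov L_j$ at $w$, divided by $\deg L_j$, converges uniformly on compact subsets of $B'$ to
$$
U_I=\max_{m\in\mathcal T}\Bigl(\alpha_m+\sum_{i\in I}m_i\nu_i\log|f_i|\Bigr).
$$
This function has the form (\ref{E:U}), for a set $\Lambda_I$ of vectors supported in $I$. We have $\#\Lambda_I\ge2$, because each $X_i$, $i\in I$, occurs in $G_j$ with at least two different exponents.

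Let $\varphi$ be a smooth function with compact support in $B'$, invariant under complex conjugation if $w$ is real. Let $\ov H$ be the trivial bundle with Green function $\varphi$ at $w$ and $0$ elsewhere. Proposition \ref{P:key} gives
$$
\lim_jh_{\ov H}(t_j)=d_w\int U_I\,dd^c\varphi .
$$
The left side does not depend on $I$. When $w$ is real, the $U_I$ are themselves invariant under conjugation. So in all cases Weyl's lemma shows that $U_I-U_J$ is harmonic for any two circuits $I$ and $J$.

If there is no circuit, (\ref{E:trdeg}) is clear. Otherwise, fix a circuit $I$, apply Lemma \ref{L:harmonic} to $U_I$, and choose $i$ with $\omega_i\ne0$. For every circuit $J$, the vector $\omega$ is a difference of two elements of $\Lambda_J$, so $i\in J$. Hence $\{1,\dots,s\}\setminus\{i\}$ contains no circuit. This means that $x_0$ and the $x_l$, $1\le l\le s$, $l\ne i$, are algebraically independent over $\ks$, which proves (\ref{E:trdeg}).\qed

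\subsection{Proof of Theorem \ref{T:main}}

By Lemma \ref{L:AMZ}(a), the $t_j$ have bounded height. Fix a nonconstant $z\in k(B)$. It suffices to compute the limit along an arbitrary non-principal ultrafilter. By (B), we may assume that $\ov H$ is nef and elementary.

Since $F$ is irreducible, its norm from $k(B)$ to $k(z)$ is, up to a factor in $k(z)^\times$, a power of $G(z,X_1,\dots,X_s)$ for some irreducible polynomial $G=\sum c_mX^m$ in $k[X_0,\dots,X_s]$. All the conjugates of $F$ have the same support. So the Newton polytope of $G$ with respect to $X_1,\dots,X_s$ is $\theta$ times that of $F$, for some rational $\theta>0$.

We have $G(x_0,\dots,x_s)=0$, and $G$ remains irreducible over $\ks$. By (\ref{E:trdeg}), it generates the ideal of relations between $x_0,\dots,x_s$. Hence the set $I$ of indices $i\ge1$ such that $X_i$ occurs in $G$ is a circuit, and Proposition \ref{P:key} applies with $G_j=G$.

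The Green functions of $\ov L_j$ and of $\theta\ov L_{\bn_j}$ differ by at most
$$
\max_m\bigl|\log|c_mz^{m_0}|_w\bigr|,
$$
which is the Green function of a fixed bundle. Applying (A) with $\ov H$ and with $\ov1$, we get
$$
\ov H\cdot\ov L_j=\theta\,\ov H\cdot\ov L_{\bn_j}+O(1),\qquad\deg L_j=\theta\deg L_{\bn_j}+O(1).
$$
By (\ref{E:sizes}), $\deg L_j\to\infty$ and $\ov H\cdot\ov L_j/\deg L_j$ is bounded. So this quotient differs from $\ov H\cdot\ov L_{\bn_j}/\deg L_{\bn_j}$ by $o(1)$, and the theorem follows from Proposition \ref{P:key}.\qed

\subsection{Proof of Theorem \ref{T:Levin}}

Suppose that there are pairwise distinct $t_j\in C_1$ with $t_j^{n_j}\in C_2$ and $[n_j]C_1\not\subset C_2$. Each exponent accounts for finitely many points, so $n_j\to\infty$. The $t_j$ are algebraic, and they have bounded height by Lemma \ref{L:AMZ}(b).

Let $k$ be a field of definition for both curves, and let $B$ be the smooth projective model of $C_1$. Let $\mathcal H$ be the smallest algebraic subgroup containing $C_1$, so that $\dim\mathcal H\ge2$. Choose a maximal family $f_1,\dots,f_s$ of characters of $\Gm^N$ that are multiplicatively independent modulo constants on $C_1$. Then $s\ge1$. The characters that are constant on $C_1$ take values in a subgroup of $k^\times$ of rank $\dim\mathcal H-s$, and they generate it.

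Let $y=(t_j^{n_j})_j\in C_2(\Omega)$, and let $\rho\le1$ be the transcendence degree of $\ks(y)$ over $\ks$. The elements $x_1,\dots,x_s$ are monomials in the coordinates of $y$. So (\ref{E:trdeg}) gives $s\le\rho+1\le2$.

Assume that $s=2$, which forces $\rho=1$. If $\dim\mathcal H=2$, then $C_2\cap\mathcal H$ is finite by hypothesis and contains all the $t_j^{n_j}$. Hence $\rho=0$, a contradiction. If $\dim\mathcal H\ge3$, some character $\chi$ has a constant value $c$ on $C_1$ that is not a root of unity. It takes the infinitely many values $c^{n_j}$ on $C_2$, so it is not constant there. As $\chi(y)\in\ks$, we again get $\rho=0$.

Assume finally that $s=1$. A character $\chi$ as above still exists, so the $t_j^{n_j}$ form an infinite subset of $C_2\cap\mathcal H$. Thus $C_2\subset\mathcal H$, and therefore $\dim\mathcal H\ge3$. Hence two characters have multiplicatively independent constant values $c_1,c_2$ on $C_1$. Their restrictions to $C_2$ satisfy a nonzero polynomial relation $P$, so $P(c_1^{n_j},c_2^{n_j})=0$ for all $j$. But $n\mapsto P(c_1^n,c_2^n)$ is a nonzero, nondegenerate linear recurrence sequence. By the Skolem--Mahler--Lech theorem it has only finitely many zeros. This contradiction completes the proof.\qed

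\end{document}
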